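\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{Nearly orthogonal vectors and the Lov\'asz theta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A family of real unit vectors is $k$-nearly orthogonal if any $k+1$ of its members include an orthogonal pair. Such families govern the Lov\'asz theta function of graphs with independence number at most $k$, which Alon and Kahale bounded by $O(n^{1-2/(k+1)})$ for graphs on $n$ vertices. We prove that the number $2$ in this exponent can be replaced by a quantity tending to infinity with $k$. The proof needs only that any $k+1$ vectors include a pair with non-positive inner product, and it shows that for $d\ge k$ at most $d^{o(k)}$ unit vectors in $\R^d$ can have this weaker property. In the other direction, for $d$ at least a fixed power of $k$ we construct $d^{\Omega(k/\log k)}$ such vectors, in a multipartite form which parallels a theorem of Nenadov and Verlinde over finite fields. The upper bounds come from a dimension-free inequality comparing the fourth moment of a Gram matrix with weighted counts of complete bipartite graphs.
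\end{abstract}

\section{Introduction}

Let $\F$ be a field. A family of non-self-orthogonal vectors in $\F^d$ is \emph{$k$-nearly orthogonal} if any $k+1$ of its members include two that are orthogonal. We write $\alpha(d,k,\F)$ for the size of a largest $k$-nearly orthogonal set. As no $d+1$ of these vectors are pairwise orthogonal, the Erd\H{o}s--Szekeres bound on Ramsey numbers gives $\alpha(d,k,\F)<\binom{d+k}{k}$.

In positive characteristic, the exponent $k$ in this bound is close to the truth. Extending work of Chawin and Haviv \cite{CH}, Haviv, Mattheus, Milojevi\'c and Wigderson \cite{HMMW} showed that $\alpha(d,k,\F)\ge d^{\delta k/\log k}$ for $d\ge k$, where $\delta>0$ depends on the characteristic. Nenadov and Verlinde \cite{NV} constructed sets of the same order in the exponent in which any $\ell+1$ subsets of size $k+1$ have a transversal of pairwise orthogonal vectors.

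Over the reals there are two classical questions. Erd\H{o}s asked for $\alpha(d,k,\R)$. Rosenfeld \cite{Ros} proved that $\alpha(d,2,\R)=2d$, Alon and Szegedy \cite{AS} gave the lower bound $d^{\Omega(\log k/\log\log k)}$, and Balla, Letzter and Sudakov \cite{BLS} gave the upper bound $O(d^{(k+1)/3})$ for fixed $k$.

The second question goes back to Lov\'asz and does not involve the dimension: how strongly can $n$ nearly orthogonal unit vectors point in a common direction? One way to measure this is the length of their sum. Another is the theta function. For a graph $G$ on $[n]$, we have \cite[Theorem 5]{Lov}
\begin{equation}\label{eq:theta}
\vartheta(G)=\max\sum_{i=1}^n\ip{c}{v_i}^2,
\end{equation}
where the maximum is over all unit vectors $c,v_1,\dots,v_n$ such that $\ip{v_i}{v_j}=0$ for every edge $ij$ of $G$. If $G$ has independence number at most $k$, then $v_1,\dots,v_n$ is $k$-nearly orthogonal. For $k=2$, Kashin and Konyagin \cite{KK} proved that $\vartheta(G)=O(n^{1/3})$, and a construction of Alon \cite{Alon} shows that this is tight. Alon and Kahale \cite{AK} extended the upper bound to every $k$, proving that
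\begin{equation}\label{eq:AK}
\vartheta(G)=O\big(n^{1-2/(k+1)}\big).
\end{equation}
Lower bounds for large $k$ come from the randomised graph products of Feige \cite{Feige}.

The saving in the exponent of \eqref{eq:AK} has order $1/k$, as one would expect from a Ramsey-type argument. We show that the true saving is of larger order. In fact, orthogonality is not needed for this. Call a family of real unit vectors \emph{$k$-nearly obtuse} if any $k+1$ of its members include two with non-positive inner product. Every $k$-nearly orthogonal family of unit vectors is $k$-nearly obtuse.

\begin{thm}\label{thm:main}
For every $C\ge1$ there is an integer $k_0$ such that the following holds for all $k\ge k_0$ and all $n$. If $v_1,\dots,v_n$ is a $k$-nearly obtuse family of unit vectors, in any dimension, then
\[
\sum_{i,j=1}^n\ip{v_i}{v_j}^2\le 2^{200C}\,n^{2-C/k}.
\]
One can take $k_0$ to be a tower of twos of height $O(C^5)$.
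\end{thm}

\begin{cor}\label{cor:main}
Let $C\ge1$ and $k\ge k_0(C)$.
\begin{enumerate}[(i)]
\item Every graph $G$ on $n$ vertices with independence number at most $k$ satisfies
\[ \vartheta(G)\le2^{100C}n^{1-C/(2k)}. \]
\item The sum of a $k$-nearly obtuse family of $n$ unit vectors has length at most $2^{50C}n^{1-C/(4k)}$.
\item A $k$-nearly obtuse family in $\R^d$ has at most $2^{200k}d^{k/C}$ members.
\end{enumerate}
\end{cor}

\noindent
Indeed, let $\Phi$ be the sum in Theorem \ref{thm:main}. It is the squared Hilbert--Schmidt norm of the matrix $\sum_iv_iv_i^\T$, whose trace is $n$. Hence $\sum_i\ip{c}{v_i}^2\le\Phi^{1/2}$ and $n^2/d\le\Phi$, which give (i) and (iii). For (ii), the Cauchy--Schwarz inequality gives $\|\sum_iv_i\|^2\le n\Phi^{1/2}$.

Our second result shows that the finite field theorem of Nenadov and Verlinde has a real counterpart with the same exponent, once right angles are replaced by obtuse ones.

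\begin{thm}\label{thm:lower}
For every $\ell\ge1$ there is $\delta>0$ such that, for all sufficiently large $k$ and all $d\ge k^{1/\delta}$, there is a set $A\subseteq\R^d$ of at least $d^{\delta k/\log k}$ unit vectors with the following property. Whenever $A_1,\dots,A_{\ell+1}\subseteq A$ have size $k+1$, one can choose $v_i\in A_i$ so that $\ip{v_i}{v_j}<0$ for all $i\ne j$.
\end{thm}

\noindent
Thus, for a given large $k$, the best value of $C$ in Theorem \ref{thm:main} lies between $\Omega((\log^*k)^{1/5})$ and $O(\log k)$. We do not close this gap. Our methods are specific to the reals, and they do not decide whether the factor $\log k$ is necessary over finite fields.

The bounds in \cite{AK,BLS} are proved by passing to the vectors that are not orthogonal to a given one, and each such step loses a fixed power of the relevant parameter. We first pass to a subfamily in which this loss is an arbitrarily small power. Such a subfamily is found by a density increment. If few pairs have positive inner product, then the fourth moment of the inner products is large compared with the second. Our main lemma turns a large fourth moment into a large \emph{second} moment on a subfamily of polynomial density. We prove this lemma in Section \ref{sec:moments}, and the two theorems in Section \ref{sec:sets}. Logarithms are natural unless a base is shown.

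\section{Fourth moments and complete bipartite graphs}\label{sec:moments}

Let $\Omega$ be a probability space and let $f\colon\Omega^2\to[0,\infty)$ be bounded and measurable. For a bipartite graph $\Gamma\subseteq[r]\times[r]$, set
\[
t(\Gamma,f)=\E\prod_{(i,j)\in\Gamma}f(x_i,y_j),\qquad \|f\|_{r,r}=t(K_{r,r},f)^{1/r^2},
\]
where $x_1,\dots,x_r,y_1,\dots,y_r$ are independent samples from $\Omega$. Two applications of H\"older's inequality, one on each side, give $\E\prod_{i,j}f_{ij}(x_i,y_j)\le\prod_{i,j}\|f_{ij}\|_{r,r}$ for non-negative $f_{ij}$ (see Hatami \cite{Hat}). Taking each $f_{ij}$ to be $f$ or $1$, we obtain
\begin{equation}\label{eq:holder}
t(\Gamma,f)\le\|f\|_{r,r}^{\,e(\Gamma)}.
\end{equation}

\begin{lem}\label{lem:moment}
For every $\epsilon\in(0,1]$ there is an integer $r$, at most a tower of twos of height $O(\epsilon^{-5})$, such that the following holds. Let $x$ be a finitely supported random unit vector in a Euclidean space $V$, let $y$ be an independent copy of $x$, and let $f(x,y)=\ip{x}{y}^2$. Then
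\[
\|f\|_{r,r}\ge\big(\E\ip{x}{y}^4\big)^{(1+\epsilon)/2}.
\]
\end{lem}

\noindent
Note that $r$ does not depend on the dimension of $V$. The closest earlier results that we know are the following. Barak, Kothari and Steurer \cite{BKS} find a subfamily of vectors in $\R^d$ whose second moment matrix is nearly of rank one. This is much more structure than we obtain, but their subfamily has density only $\exp(-\tilde O(\sqrt d))$. In additive combinatorics, Cohen and Zakharov \cite{CZ} find structure in sets $A\subseteq\F_2^n$ with $|A+A|\le|A|^{2-\epsilon}$, and Bateman and Katz \cite{BK} study sets whose higher energies grow as slowly as possible. Like the latter, we begin by choosing an extremal spectral level. We then double it repeatedly by reflection, a device familiar from Gowers norms and from the work of Conlon and Lee \cite{CL} on graph norms.

Fix the random vector $x$, and let
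\[ \rho_M=\E\,(xx^\T)^{\otimes M}. \]
This is a positive semidefinite operator on $V^{\otimes M}$ of trace $1$. If $I$ is a set of tensor factors, we write $\rho_I$ for the copy of $\rho_{|I|}$ acting on these factors. Since $xx^\T\preceq\Id$, we have
\begin{equation}\label{eq:marginal}
\rho_I\preceq\rho_{I'}\otimes\Id\qquad\text{whenever }I'\subseteq I.
\end{equation}

A \emph{test of order $M$} is a triple $(M,\nu,R)$, with $M\ge 1$ and $\nu,R>0$, for which there is an operator $Q$ on $V^{\otimes M}$ satisfying
\[
\|Q\|_{\op}\le1,\qquad\|Q\|_{\HS}^2\le R,\qquad\tr(\rho_MQ)=\E\ip{x^{\otimes M}}{Qx^{\otimes M}}\ge\nu.
\]
We say that $Q$ \emph{witnesses} the test. Every test has $\nu\le1$ and $\nu^2\le R$. The $M$ tensor factors of the domain of $Q$ are its \emph{inputs}, and those of the codomain are its \emph{outputs}. Permuting the inputs, or the outputs, affects none of the three conditions.

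Let $I$ be a set of $N$ outputs, and write the codomain as $V^{\otimes I}\otimes W$. For a unit vector $e\in V^{\otimes I}$, put $Q_e=(e^\T\otimes\Id)Q\colon V^{\otimes M}\to W$. Given an orthogonal projection $P$ on $V^{\otimes I}$ and an orthonormal basis $B$ of its range, the \emph{reflection of $Q$ along $P$} is
\[
Q^P=\sum_{e\in B}Q_e\otimes Q_e^\T\colon\ V^{\otimes M}\otimes W\to W\otimes V^{\otimes M}.
\]
It has $2M-N$ inputs and as many outputs. It factors through $W\otimes V^{\otimes I}\otimes W$ as
\begin{equation}\label{eq:factor}
Q^P=(\Id_W\otimes Q^\T)(\Id_W\otimes P\otimes\Id_W)(Q\otimes\Id_W),
\end{equation}
so $\|Q^P\|_{\op}\le\|Q\|_{\op}^2$.

\begin{lem}\label{lem:reflect}
Let $Q$ witness the test $(M,\nu,R)$, let $I$ be a set of $N\ge1$ outputs, and put $\Lambda=\log_2(R/\nu^2)+3$ and $L=8\Lambda^2$. There are an orthogonal projection $P$ on $V^{\otimes I}$ and numbers $\pi,S>0$ such that
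\begin{enumerate}[(i)]
\item $P$ witnesses $(N,\pi,S)$, and $P\preceq(2S/\pi)\rho_I$;
\item $(P\otimes\Id)Q$ witnesses $(M,\nu/L,R)$;
\item $Q^P$ witnesses $\big(2M-N,\ \nu^2/(L^2\pi),\ 4R^2/S\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P_0$ be the projection onto the span of the eigenvectors of $\rho_I$ with eigenvalue at most $\nu^2/(4R)$. By \eqref{eq:marginal},
\[
\|\rho_M(P_0\otimes\Id)\|_{\HS}\le\|\rho_M^{1/2}\|_{\HS}\,\|\rho_M^{1/2}(P_0\otimes\Id)\|_{\op}\le\frac{\nu}{2\sqrt R},
\]
and hence $\tr(\rho_M(P_0\otimes\Id)Q)\le\nu/2$. The remaining eigenvalues lie in at most $\Lambda$ disjoint intervals of the form $(\zeta,2\zeta]$. For one of these intervals, the corresponding spectral projection $P_1$ satisfies
\[ \tr(\rho_M(P_1\otimes\Id)Q)\ge\nu_1:=\nu/(2\Lambda). \]

By the singular value decomposition, the range of $P_1$ has an orthonormal basis $B_1$ for which the operators $Q_e$, $e\in B_1$, are pairwise orthogonal in the Hilbert--Schmidt inner product. Put
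\[
\sigma_e=\|Q_e\|_{\HS},\qquad p_e=\ip{e}{x^{\otimes N}},\qquad q_e=\ip{x^{\otimes(M-N)}}{Q_ex^{\otimes M}}.
\]
Then $\sum_e\sigma_e^2\le R$, $\sum_ep_e^2\le1$ and $\sum_e\E\,p_eq_e\ge\nu_1$. Bessel's inequality gives $\sum_{e\in B}q_e^2\le\max_{e\in B}\sigma_e^2$ for every non-empty $B\subseteq B_1$. Therefore, the vectors $e$ with $\sigma_e\le\nu_1/2$ contribute at most $\nu_1/2$ to $\sum_e\E\,p_eq_e$. The other values $\sigma_e$ lie in at most $\lceil\log_2(2\sqrt R/\nu_1)\rceil\le2\Lambda$ disjoint intervals of the form $(\sigma,2\sigma]$. For one of them, the set $B=\{e\in B_1:\sigma<\sigma_e\le2\sigma\}$ satisfies
\begin{equation}\label{eq:class}
\sum_{e\in B}\E\,p_eq_e\ge\frac{\nu_1}{4\Lambda}=\frac\nu L.
\end{equation}

Let $P$ be the projection onto the span of $B$, and set $\pi=\tr(\rho_IP)=\sum_{e\in B}\E\,p_e^2$ and $S=R/\sigma^2$. As $|B|\le S$, the operator $P$ witnesses $(N,\pi,S)$. Moreover, $\pi\le2\zeta S$ and $P\preceq P_1\preceq\rho_I/\zeta$, which proves (i). Part (ii) is \eqref{eq:class}. Finally, by \eqref{eq:class} and the Cauchy--Schwarz inequality,
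\[
\tr(\rho_{2M-N}Q^P)=\sum_{e\in B}\E\,q_e^2\ge\frac{\nu^2}{L^2\pi},
\]
while $\|Q^P\|_{\HS}^2=\sum_{e\in B}\sigma_e^4\le4\sigma^2R=4R^2/S$. This proves (iii).
\end{proof}

The point of (iii) is that, in the coordinates $(M,\log\nu,\log R)$ and up to small errors, the original test is the midpoint of the tests witnessed by $P$ and $Q^P$. We will start from a test which nearly minimises a concave function of its normalised coordinates. Then $P$ can rarely be much worse than this test, as otherwise repeated reflection would improve on it.

\begin{proof}[Proof of Lemma \ref{lem:moment}]
Set $\eta=\epsilon/15$, $\tau=\eta^3/20$ and $\delta=\eta^5/200$. Let $m_0=\lceil4/\eta\rceil$ and $m_{j+1}=m_j2^{m_j}$, and take $r=m_{\lceil2/\delta\rceil+1}$. Define $H$ by
\[ \E\ip{x}{y}^4=\tr\rho_2^2=e^{-2H}. \]
If $H=0$, then $f=1$ almost surely and we are done. Otherwise, write $\|f\|_{r,r}=e^{-gH}$ with $g\ge0$. We have to show that $g\le1+\epsilon$. Replacing $x$ by a tensor product of $T$ independent copies of $x$ multiplies $H$ by $T$ and does not change $g$. We may thus assume that $H$ is large in terms of $\epsilon$. Below, $o(1)$ denotes a quantity which tends to $0$ as $H\to\infty$ with $\epsilon$ fixed, uniformly in the distribution of $x$.

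\paragraph{Choosing a test.}
To a test $(M,\nu,R)$ we associate the non-negative numbers
\[
u=\frac{\log(R/\nu^2)}{MH},\qquad w=\frac{\log(1/\nu)}{MH},\qquad F=u+\eta(1-e^{-w}).
\]
Let $F^*(M)$ be the infimum of $F$ over all tests of order at most $M$. The operator $\rho_2$ witnesses $(2,e^{-2H},e^{-2H})$, which has $u=1$. So $0\le F^*(m_j)\le1+\eta$ for all $j$, and there is $j\le\lceil2/\delta\rceil$ with $F^*(m_{j+1})\ge F^*(m_j)-\delta$.

Take a test $(m,\nu,R)$ with $m\le m_j$ and $F\le F^*(m_j)+\delta/2$, witnessed by $Q$. By Jensen's inequality, $Q\otimes Q$ witnesses $(2m,\nu^2,R^2)$, which has the same $u$ and $w$. Hence we may assume that $m>m_j/2\ge2/\eta$.

Next, we replace $Q$ by a spectral projection of $\rho_m$. Let $\zeta_a$ be the eigenvalues of $\rho_m$, and let $c_a$ be the diagonal entries of $Q$ in a corresponding orthonormal eigenbasis. Then $|c_a|\le1$, $\sum_ac_a^2\le R$ and $\sum_a\zeta_ac_a\ge\nu$. The terms with $\zeta_a\le\nu^2/(4R)$ contribute at most $\nu/2$ to the last sum, by the Cauchy--Schwarz inequality and $\sum_a\zeta_a=1$. So for some $\theta>0$, the terms with $\zeta_a\in(\theta,2\theta]$ contribute at least $\nu/(2\Lambda)$, where $\Lambda=\log_2(R/\nu^2)+3=O(mH)$. Let $\Pi$ be the spectral projection of this interval, let $R_0$ be its rank, and put $\nu_0=\theta R_0$. Then $\Pi$ witnesses $(m,\nu_0,R_0)$, and
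\[
\frac{\nu}{2\Lambda}\le2\theta\min\big\{R_0,\sqrt{R_0R}\big\}.
\]
The parameters $u_0,w_0,F_0$ of this test therefore satisfy $w_0\le w+o(1)$ and $u_0\le u+o(1)$, and so $F_0\le F^*(m_j)+\delta$. In particular, $u_0\le1+2\eta$. As $R_0\ge1$, we also have $w_0\le u_0/2\le1$. We record that
\begin{equation}\label{eq:Pi}
\Pi\preceq\theta^{-1}\rho_m,\qquad\theta^{-1}=e^{mH(u_0-w_0)},
\end{equation}
and that
\begin{equation}\label{eq:optimal}
F\ge F_0-2\delta\qquad\text{for every test of order at most }m2^m.
\end{equation}
All tests in the rest of the proof have order at most $m2^m$.

\paragraph{The excess of a test.}
Let $\kappa=\eta e^{-w_0}\in[\eta/3,\eta]$, and define the \emph{excess} of a test as $\Delta=u-u_0+\kappa(w-w_0)$. Then
\begin{equation}\label{eq:linear}
M\Delta=\frac{\log R+(2+\kappa)\log(1/\nu)}{H}-M(u_0+\kappa w_0)
\end{equation}
is linear in $(M,\log\nu,\log R)$. With $z=w-w_0$, we also have
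\[ \Delta=F-F_0+\kappa(e^{-z}-1+z). \]
The last term is non-negative, and it is at least $\eta^3/9>\tau+2\delta$ if $|z|\ge\eta$. Hence \eqref{eq:optimal} implies that every test satisfies
\begin{equation}\label{eq:excess-lower}
\Delta\ge-2\delta,
\end{equation}
and that
\begin{equation}\label{eq:close}
\Delta\le\tau\quad\Longrightarrow\quad|w-w_0|\le\eta\ \text{ and }\ u\le u_0+\tau+\eta^2\le u_0+\eta.
\end{equation}

\paragraph{Networks.}
A \emph{network of depth $i$} is an operator $Q=GUG'$ on some $V^{\otimes M}$ with the following structure.
\begin{itemize}
\item The outputs are partitioned into $2^i$ \emph{rows}, and so are the inputs. Every row has size between $m-i$ and $m$, and
\begin{equation}\label{eq:rows}
UU^\T\preceq\theta^{-2^i}\bigotimes_{\text{output rows }X}\rho_X,\qquad
U^\T U\preceq\theta^{-2^i}\bigotimes_{\text{input rows }Y}\rho_Y.
\end{equation}
\item There is a collection of pairwise disjoint non-empty sets of outputs, called \emph{columns}, each meeting every row at most once. Outputs in no column are \emph{free}. The operator $G$ is the tensor product of the identity on the free outputs and of orthogonal projections $P_I$, one on each column $I$, which satisfy
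\begin{equation}\label{eq:columns}
P_I\preceq e^{|I|H(u_0-w_0+3\eta)}\rho_I.
\end{equation}
The operator $G'$ has the same form with respect to a collection of columns of inputs.
\end{itemize}
By \eqref{eq:Pi}, $\Pi$ is a network of depth $0$ without columns.

Suppose that $Q=GUG'$ is a network of depth $i$, that $I$ is a set of free outputs meeting every row at most once, and that $P$ is an orthogonal projection on $V^{\otimes I}$. We claim that $Q^P$ is a network of depth $i+1$. As $I$ is free, we have $G=\Id\otimes G_W$ for an operator $G_W$ on $W$, and
\[ Q^P=(G_W\otimes G')\,U^P\,(G'\otimes G_W). \]
On each side of $Q^P$, take as rows the sets $X\setminus I$ and $Y$, where $X$ and $Y$ range over the old output and input rows, and take as columns the old columns of both kinds. Only \eqref{eq:rows} needs to be checked. By \eqref{eq:marginal} we have $UU^\T\preceq D\otimes\Id$, where $D=\theta^{-2^i}\bigotimes_X\rho_{X\setminus I}$ acts on $W$. Hence \eqref{eq:factor} gives
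\[
U^P(U^P)^\T\preceq(\Id_W\otimes U^\T)(D\otimes P\otimes\Id_W)(\Id_W\otimes U)\preceq D\otimes U^\T U,
\]
which yields the first inequality in \eqref{eq:rows}. The second one follows from it, since $(U^P)^\T=\sum_eU_e^\T\otimes U_e$ is obtained from $U^P$ by exchanging the two tensor factors.

\paragraph{The process.}
We maintain a network $Q$ and a test $(M,\nu,R)$ that it witnesses, starting with $\Pi$ and $(m,\nu_0,R_0)$. Let $J=\lfloor\eta m\rfloor\ge\eta m/2$. In each round, let $i$ be the current depth, and form a set $I$ by taking one free output from every row that has one. If $i=J$ or $|I|<\eta2^i$, stop. Otherwise, apply Lemma \ref{lem:reflect} to obtain $P$, $\pi$ and $S$, and let $\Delta_I$ be the excess of the test $(|I|,\pi,S)$.

\medskip\noindent
\textbf{Case 1:} $\Delta_I\le\tau$. By \eqref{eq:close}, we have $S/\pi\le e^{|I|H(u_0-w_0+2\eta)}$. As $H$ is large, Lemma \ref{lem:reflect}(i) shows that $P$ satisfies \eqref{eq:columns}. Declare $I$ to be a column, and replace $Q$ by $(P\otimes\Id)Q$ and the test by the one in Lemma \ref{lem:reflect}(ii).

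\medskip\noindent
\textbf{Case 2:} $\Delta_I>\tau$. Replace $Q$ by $Q^P$ and the test by the one in Lemma \ref{lem:reflect}(iii). The depth increases by one.

\medskip
Case 1 occurs at most $m$ times in succession, so the number of rounds is bounded in terms of $\epsilon$. We follow the quantity $\Sigma=2^{-i}M\Delta$, where $\Delta$ is the excess of the current test. Initially $\Sigma=0$. As long as $\Sigma\le o(1)$, we have $u\le3$, and so the factor $L$ in Lemma \ref{lem:reflect} satisfies $(\log L)/H=o(1)$. By \eqref{eq:linear}, Case 1 then changes $\Sigma$ by $o(1)$. Case 2 replaces $M\Delta$ by $2M\Delta-|I|\Delta_I+o(1)$, and so it decreases $\Sigma$ by at least $\eta\tau/2-o(1)$. By induction, throughout the process we have
\begin{equation}\label{eq:Sigma}
\Sigma\le-i\eta\tau/2+o(1).
\end{equation}
For $i=J$ this would give $\Sigma\le-\eta^5m/80+o(1)$. However, \eqref{eq:excess-lower} and $M\le2^im$ give $\Sigma\ge-2\delta m=-\eta^5m/100$. Thus the process stops with $i<J$ and $|I|<\eta2^i$.

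\paragraph{The final network.}
Let $Q=GUG'$ and $(M,\nu,R)$ be the final network and test, and put $M_0=2^im$. Then $(1-\eta)M_0\le M\le M_0$, and fewer than $\eta M_0$ outputs are free. By \eqref{eq:Sigma} and \eqref{eq:close}, the final test has $w\le w_0+\eta$.

Let $\Gamma$ be the bipartite graph between the output rows and the output columns in which a row and a column are adjacent if they intersect. Both sides have at most $m2^m\le r$ vertices. A row and a column share at most one output, so $e(\Gamma)$ is the number of outputs that are not free, and $(1-2\eta)M_0\le e(\Gamma)\le M_0$. From the definition of $\rho_M$,
\[
\tr\Big[\Big(\bigotimes_{\text{columns }I}\rho_I\otimes\Id\Big)\Big(\bigotimes_{\text{rows }X}\rho_X\Big)\Big]=t(\Gamma,f).
\]
Using \eqref{eq:rows}, \eqref{eq:columns} and \eqref{eq:holder}, we obtain a new bound on the norm of $Q$:
\[
\|Q\|_{\HS}^2\le\tr(GUU^\T)\le\theta^{-2^i}e^{M_0H(u_0-w_0+3\eta)}\,t(\Gamma,f)\le R',
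\]
where $\log R'=M_0H\big(2u_0-2w_0+3\eta-(1-2\eta)g\big)$. So $(M,\nu,R')$ is also a test. Its first parameter $u'$ satisfies
\[
Mu'=\frac{\log R'}{H}+2Mw\le M_0\big(2u_0+5\eta-(1-2\eta)g\big).
\]
On the other hand, \eqref{eq:optimal} gives $u'\ge F_0-2\delta-\eta\ge u_0-2\eta$, and hence $Mu'\ge(1-\eta)M_0u'\ge M_0(u_0-4\eta)$. Comparing the two bounds,
\[ (1-2\eta)g\le u_0+9\eta\le1+11\eta. \]
As $\eta\le1/15$, it follows that $g\le1+15\eta=1+\epsilon$.
\end{proof}

\section{Nearly Obtuse Sets}\label{sec:sets}

For a non-empty finite family $X$ of unit vectors, let $\rho(X)=\E\,xx^\T$ and
\[
a(X)=\E\ip{x}{y}^2=\tr\rho(X)^2,\qquad b(X)=\E\ip{x}{y}^4,
\]
where $x$ and $y$ are independent uniformly random members of $X$. The next lemma is the density increment described in the introduction. The passage from $\|f\|_{r,r}$ to a dense pair of subsets is a simple form of the sifting argument of Kelley, Lovett and Meka \cite{KLM}.

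\begin{lem}\label{lem:dense}
Let $\epsilon$ and $r$ be as in Lemma \ref{lem:moment}, let $0<\lambda\le4^{-1/\epsilon}$, and put $p=\lambda^{7\epsilon}$ and $K=r^2/\epsilon^2$. Every family $X$ with $a(X)\ge\lambda$ has a subfamily $Y$ with $|Y|\ge p^K|X|$ in which at least $p|Y|^2$ ordered pairs have positive inner product.
\end{lem}

\begin{proof}
We first show that every non-empty family $Y$ has a subfamily $Y'$ with
\begin{equation}\label{eq:increment}
|Y'|\ge\tfrac12a(Y)^{2r^2}|Y|\qquad\text{and}\qquad a(Y')\ge\tfrac12b(Y)^{(1+\epsilon)/2}.
\end{equation}
Consider $f(x,y)=\ip{x}{y}^2$ with the uniform measure on $Y$, and let $\gamma=\|f\|_{r,r}$. By Lemma \ref{lem:moment}, we have $\gamma\ge b(Y)^{(1+\epsilon)/2}\ge a(Y)^2$. Build $K_{r,r}$ by adding one edge at a time. At some step we pass from a graph $\Gamma$ to a graph $\Gamma'$ with $t(\Gamma',f)\ge\gamma\,t(\Gamma,f)$. Since $f\le1$, also $t(\Gamma',f)\ge\gamma^{r^2}$, and therefore
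\[ t(\Gamma',f)-\tfrac\gamma2\,t(\Gamma,f)\ge\tfrac12\gamma^{r^2}. \]
Fix all variables other than the two ends of the new edge in the best way. This gives functions $\phi,\psi\colon Y\to[0,1]$ with
\[ \E\,\phi(x)\psi(y)\big(f(x,y)-\gamma/2\big)\ge\tfrac12\gamma^{r^2}. \]
The left-hand side is bilinear, so we may assume that $\phi$ and $\psi$ are the indicators of subfamilies $Y_1$ and $Y_2$. Both have size at least $\frac12\gamma^{r^2}|Y|$, and $\tr(\rho(Y_1)\rho(Y_2))\ge\gamma/2$. By the Cauchy--Schwarz inequality, one of $a(Y_1)$ and $a(Y_2)$ is at least $\gamma/2$. This proves \eqref{eq:increment}.

Start with $Y=X$, and replace $Y$ by $Y'$ as long as $b(Y)>\lambda^{-6\epsilon}a(Y)^2$. Each step keeps at least a $\lambda^{3r^2}$ fraction of the vectors, and multiplies $a(Y)$ by at least
\[ \tfrac12\lambda^{-3\epsilon}a(Y)^\epsilon\ge\tfrac12\lambda^{-2\epsilon}\ge\lambda^{-\epsilon}. \]
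Since $a(Y)\le1$, there are at most $1/\epsilon$ steps. At the end, $|Y|\ge\lambda^{3r^2/\epsilon}|X|\ge p^K|X|$ and $b(Y)\le\lambda^{-6\epsilon}a(Y)^2$.

Let $Z=\ip{x}{y}$ for independent uniform $x,y\in Y$. As $\E Z=\|\E x\|^2\ge0$, H\"older's inequality gives
\[
\E\max\{Z,0\}\ge\tfrac12\E|Z|\ge\tfrac12\,a(Y)^{3/2}b(Y)^{-1/2}\ge\tfrac12\lambda^{3\epsilon}a(Y)^{1/2}.
\]
By the Cauchy--Schwarz inequality, $\Pr[Z>0]\ge\lambda^{6\epsilon}/4\ge p$.
\end{proof}

We cannot afford to apply Lemma \ref{lem:dense} once for each of $k$ vectors, because every application loses a factor $p^K$. Dependent random choice (see Fox and Sudakov \cite{FS}) lets us double the number of vectors with each application.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\epsilon=1/(100C)$, let $r$ and $K$ be as in Lemma \ref{lem:dense}, and take $k_0=\lceil9(K+2)^2\rceil$. Put $\rho=\frac1n\sum_iv_iv_i^\T$ and
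\[
\lambda_0=\tr\rho^2=\frac1{n^2}\sum_{i,j}\ip{v_i}{v_j}^2,\qquad\lambda=4^{-1/\epsilon}\lambda_0,\qquad p=\lambda^{7\epsilon}\le\tfrac12.
\]
The numbers $\ip{v_i}{\rho v_i}$ lie in $[0,1]$ and have average $\lambda_0$. So the family $X$ of those $v_i$ with $\ip{v_i}{\rho v_i}\ge\lambda_0/2$ has size at least $\lambda_0n/2\ge\lambda n$. Every non-empty $X'\subseteq X$ has $\tr(\rho(X')\rho)\ge\lambda_0/2$, and hence $a(X')\ge\lambda_0/4\ge\lambda$ by the Cauchy--Schwarz inequality. Thus Lemma \ref{lem:dense} applies to all non-empty subfamilies of $X$.

Form a graph on $X$ by joining two members if their inner product is positive, so that every vertex has a loop. For powers of two $s$, define $h(1)=0$ and
\[ h(2s)=K+4s+2+\tfrac43h(s). \]
By induction, $h(s)\le6s+3(K+2)(\sqrt s-1)$. We claim that every $X'\subseteq X$ with $|X'|\ge p^{-h(s)}$ contains a clique on $s$ distinct vertices.

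This is clear for $s=1$. Suppose that it holds for $s$, and let $|X'|\ge p^{-h(2s)}$. Lemma \ref{lem:dense} gives $Y\subseteq X'$ with $|Y|\ge p^{-4s-2-4h(s)/3}$ and at least $p|Y|^2$ adjacent ordered pairs. Choose $4s$ vertices of $Y$ independently and uniformly, and let $B$ be their common neighbourhood in $Y$. By convexity, $\E|B|\ge p^{4s}|Y|$. Call an $s$-subset of $Y$ \emph{bad} if it has fewer than $|Y|^{3/4}$ common neighbours in $Y$. The expected number of bad subsets of $B$ is at most $|Y|^s(|Y|^{-1/4})^{4s}=1$. Deleting one vertex from each of them, we find a set $B'\subseteq Y$ with no bad subset and
\[ |B'|\ge p^{4s}|Y|-1\ge p^{-h(s)}. \]
By the induction hypothesis, $B'$ contains a clique of size $s$. This clique has at least $|Y|^{3/4}-s\ge8^sp^{-h(s)}-s\ge p^{-h(s)}$ common neighbours outside itself, and these contain a second clique of size $s$. The union of the two cliques proves the claim.

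Now let $s$ be the least power of two larger than $k$. Then $9(K+2)^2\le s\le2k$, so $h(s)\le7s\le14k$. Our family is $k$-nearly obtuse, so the graph has no clique of size $s$, and
\[ \lambda n\le|X|<p^{-14k}=\lambda^{-98\epsilon k}. \]
Since $\epsilon k\ge1$, we get $n\le\lambda^{-100\epsilon k}=\lambda^{-k/C}$. Therefore $\lambda_0=2^{200C}\lambda\le2^{200C}n^{-C/k}$, as required.
\end{proof}

It remains to prove the lower bound. As in \cite{AS,HMMW,NV}, we take tensor products of independent random vectors. Those constructions use that a product vanishes as soon as one factor does. We use instead that a product of many independent non-negative factors is usually much smaller than its mean.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $h=\lfloor(k+1)/(\ell+1)\rfloor$ and $q=h^5$. On the unit sphere of $\R^q$ with the uniform measure, consider the function $f(x,y)=\sqrt q\,|\ip{x}{y}|$. We claim that, for large $h$,
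\begin{equation}\label{eq:sphere}
\|f\|_{h,h}\le0.94.
\end{equation}
Let $x_1,\dots,x_h$ be independent and uniform. By the standard estimate $\Pr[|\ip{x_1}{x_2}|>s]\le2e^{-qs^2/2}$, with probability at least $1-h^2e^{-h^3/200}$ all their pairwise inner products are at most $1/(10h)$ in absolute value. In that case, the eigenvalues of their Gram matrix lie in $[0.9,1.1]$. Fix such vectors, and let $z$ be a standard Gaussian vector in $\R^q$. The density of $(\ip{x_i}{z})_{i\le h}$ is at most $(1.1/0.9)^{h/2}$ times that of $h$ independent centred Gaussians of variance $1.1$. Since $z/\|z\|$ is uniform and independent of $\|z\|$, and $\E\|z\|^h\ge q^{h/2}$, we have
\[
\E_y\prod_{i=1}^hf(x_i,y)\le\E_z\prod_{i=1}^h|\ip{x_i}{z}|\le\Big(\frac{1.1}{0.9}\cdot\frac{2.2}{\pi}\Big)^{h/2}\le0.93^h.
\]
Using $f\le\sqrt q$ in the remaining case, we obtain
\[ t(K_{h,h},f)\le0.93^{h^2}+h^2e^{-h^3/200}q^{h^2/2}\le0.94^{h^2} \]
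for large $h$, which is \eqref{eq:sphere}.

Let $m$ be the largest integer with $q^{2m}\le d$. If $\delta$ is small enough in terms of $\ell$, then $d\ge k^{1/\delta}$ implies $m\ge40\ell^2$. Put $n=\lfloor e^{mh/(50\ell^2)}\rfloor$. For each $i\in[n]$, let $y_i=x_1^{(i)}\otimes\dots\otimes x_m^{(i)}$, where all factors are independent uniform unit vectors in $\R^q$, and define
\[ w_i=q^{m/2}\big(y_iy_i^\T-q^{-m}\Id\big)\in\R^{q^{2m}}\subseteq\R^d. \]
These vectors have the same non-zero length and are almost surely distinct. Moreover,
\[
\ip{w_i}{w_j}=\prod_{s=1}^mf\big(x_s^{(i)},x_s^{(j)}\big)^2-1.
\]
Call a pair $ij$ \emph{bad} if this is non-negative.

Let $B,B'\subseteq[n]$ be disjoint sets of size $h$, and let $\Gamma\subseteq B\times B'$. By Markov's inequality, \eqref{eq:holder} and \eqref{eq:sphere}, the probability that all pairs in $\Gamma$ are bad is at most $t(\Gamma,f)^m\le0.94^{m\,e(\Gamma)}$. So the probability that some such $B$ and $B'$ have at least $h^2/\ell^2$ bad pairs between them is at most
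\[
n^{2h}\,2^{h^2}\,0.94^{mh^2/\ell^2}\le\exp\Big(h^2\Big(0.7-0.02\,\frac{m}{\ell^2}\Big)\Big)<1.
\]
Fix an outcome in which this does not happen and the $w_i$ are distinct, and let $A$ consist of the vectors $w_i/\|w_i\|$.

Given $A_1,\dots,A_{\ell+1}\subseteq A$ of size $k+1$, greedily choose pairwise disjoint subsets $B_i\subseteq A_i$ of size $h$, and pick $v_i\in B_i$ independently and uniformly. The expected number of bad pairs among $v_1,\dots,v_{\ell+1}$ is less than $\binom{\ell+1}{2}/\ell^2\le1$, so for some choice there are none. Finally, $m=\Omega(\log d/\log k)$ and $h=\Omega(k/\ell)$, so $n\ge d^{\delta k/\log k}$ if $\delta$ is small enough in terms of $\ell$.
\end{proof}

\end{document}
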